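\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\tr{\operatorname{tr}}
\newcommand\one{\mathbf 1}
\newcommand\eps{\varepsilon}
\newcommand\cH{\mathcal H}
\newcommand\cE{\mathcal E}
\newcommand\av[1]{\bigl\langle #1\bigr\rangle}
\newcommand\dto{\overset{\mathrm d}{\longrightarrow}}
\newcommand\dc{d_{\mathrm{cond}}}
\newcommand\rc{r_{\mathrm{cond}}}
\newcommand\rks{r_{\mathrm{KS}}}
\newcommand\ort{\one_{\mathrm{ort}}}

\title[Counting colourings up to condensation]
{Complex zeros and approximate counting for colourings of random graphs up to
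the condensation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic algorithm that, for almost every graph $G(n,d/n)$ and
every $\eps\in(0,1)$, computes the number of proper $q$-colourings within a
factor $e^{\eps}$ in time $n(\eps^{-1}\log n)^{O(1)}$. It works for every
$q\ge3$ and every $d$ below the condensation threshold, which is asymptotic to
$2q\log q$. The earlier approximation schemes known to us require $d=O(q)$.

The algorithm rests on a limit theorem. With the temperature taken complex, the
normalized partition function converges in distribution as an analytic function
near the real segment joining infinite and zero temperature, and the limit has
no zeros there. Above the condensation threshold, no such zero-free region
exists. The limit theorem and the algorithm extend to a class of symmetric random
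constraint satisfaction problems that includes not-all-equal $k$-SAT.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{S:intro}

For a graph $G$ on $[n]$ and an integer $q\ge3$, the \emph{Potts partition
function} is the polynomial
\begin{equation}\label{Z}
 Z_n(y):=\sum_{\sigma\in[q]^n}y^{H(\sigma)},
\end{equation}
where $H(\sigma)$ is the number of edges that are monochromatic under $\sigma$.
Thus $Z_n(1)=q^n$, while $Z_n(0)$ is the number of proper $q$-colourings.

A long-standing problem is to determine the $q$ and $d$ for which $Z_n(0)$ can
be approximated with relative error $\eps$, in time polynomial in $n$ and
$1/\eps$, for a typical random graph $G=G(n,d/n)$. This problem and the closely
related sampling problem have been studied in, among other papers,
\cite{DFFV,MS,YZ,Ef,EHSV}. For large $d$, Efthymiou, Hayes, \v Stefankovi\v c and
Vigoda \cite{EHSV} prove rapid mixing of the Glauber dynamics when $q\ge1.77d$,
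and Efthymiou \cite{Ef} gives a sampler with a fixed polynomially small error
when $q\ge(1+o(1))d$. As far as we know, all previous approximation schemes need
$q$ to be at least of order $d$.

Colourings exist with far fewer colours. The \emph{condensation threshold} is
\begin{equation}\label{dc}
 \dc(q):=\sup\bigl\{d:\ Z_n(0)^{1/n}\to q(1-1/q)^{d/2}
 \text{ in probability}\bigr\}.
\end{equation}
It was determined for large $q$ in \cite{BCHRV} and for all $q\ge3$ in
\cite{CKPZ}. It satisfies
\begin{equation}\label{dcval}
 \dc(q)=(2q-1)\log q-2\log2+o(1)\qquad\text{as }q\to\infty,
\end{equation}
so it is within $O(1)$ of the average degree at which colourings cease to exist.
Our first theorem solves the counting problem up to this threshold. We write
w.h.p.\ for ``with probability tending to $1$ as $n\to\infty$''.

\begin{theorem}\label{Tcol}
Let $q\ge3$ and $G=G(n,d/n)$.
\begin{enumerate}
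\item[(i)] If $0<d<\dc(q)$, then there is an open set $U\subset\mathbb C$
containing $[0,1]$ such that w.h.p.\ $Z_n$ has no zero in $U$.
\item[(ii)] If $0<d<\dc(q)$, then there are a constant $C=C(q,d)$ and a
deterministic algorithm with the following property. W.h.p.\ $G$ is such that,
for every $\eps\in(0,1)$, the algorithm computes $\log Z_n(0)$ with additive
error at most $\eps$ in time $n(\eps^{-1}\log n)^C$.
\item[(iii)] If $d>\dc(q)$, then no set $U$ as in \textup{(i)} exists.
\end{enumerate}
\end{theorem}

\begin{remark}
By \eqref{dcval}, it suffices to have $q\ge(\frac12+o(1))\,d/\log d$. No
polynomial-time algorithm is known that \emph{finds} a colouring with
$(1-c)\,d/\log d$ colours, and in that range the set of colourings shatters into
clusters \cite{AC}. Thus counting remains feasible past this barrier.
Theorem~\ref{Tcol} does not give a search or sampling algorithm, because fixing
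the colours of vertices destroys the symmetry that we use.
\end{remark}

\begin{remark}\label{Rreal}
For $d<\dc(q)$, the limit distribution of the normalized number of colourings is
known \cite{CKM}; see \cite{CEJKK} for positive temperature. The proofs use small
subgraph conditioning \cite{RW,J95}. That method approximates $Z_n(0)$ by means
of short cycles to any \emph{fixed} accuracy, with any fixed failure probability.
The content of (ii) is that $\eps$ is arbitrary, for example $n^{-10}$, and that
the exceptional set of graphs does not depend on $\eps$.
\end{remark}

Our approach comes from the work of Fill and Janson \cite{FJ} on sums of powers
of subtree sizes in random trees. They make the exponent complex, deduce
tightness in a space of analytic functions from a moment bound, and identify the
limit only for exponents where this is easy. Uniqueness of analytic continuation
then gives convergence for all the others. We treat $y$ in the same way, with
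$y=1$ as the easy point. Convergence of analytic functions controls their zeros,
and this leads to the algorithm.

It is no harder to work with a general model. Fix $q,k\ge2$ and a probability
distribution on a set of functions $h:[q]^k\to\{0,1\}$. A \emph{random
constraint} $a$ consists of a random $h$ and variables $x_1,\dots,x_k$ that are
uniform in $[n]$, all independent. An assignment $\sigma\in[q]^n$
\emph{violates} $a$ if $h_a(\sigma):=h(\sigma_{x_1},\dots,\sigma_{x_k})=1$.
The instance $G$ consists of $m$ independent random constraints, where
$m/n\to r\in(0,\infty)$. We define $Z_n$ by \eqref{Z}, with
$H(\sigma):=\sum_ah_a(\sigma)$. The instance is \emph{proper} if no constraint
has a repeated variable; the probability of this tends to $e^{-rk(k-1)/2}$.

Throughout, we assume that the following hold for some $p\in(0,1)$.
\begin{enumerate}
\item[(S)] If $\omega$ is uniform in $[q]^k$, then
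$\E(h(\omega)\mid\omega_i=\alpha)=p$ for every fixed $h$, every position $i$ and
every $\alpha\in[q]$.
\item[(B)] If $h$ is random and $\omega_1,\dots,\omega_k$ are i.i.d.\ with any
distribution on $[q]$, then $\E h(\omega)\ge p$.
\end{enumerate}
These are versions of the symmetry and balance conditions in \cite{CEJKK,CKM}. At
$y=0$ we sometimes need one more condition.
\begin{enumerate}
\item[(E)] For every $h$, all positions $i\ne j$ and every $\alpha$, there are
more than $q/2$ values $\beta$ such that $h(\omega)=0$ for some $\omega$ with
$\omega_i=\alpha$ and $\omega_j=\beta$.
\end{enumerate}

Put $g:=p-h$ and $g_a:=p-h_a$, and let
\[
 \xi(y):=1-(1-y)p,\qquad u(y):=(1-y)/\xi(y).
\]
Then $y^h=\xi(y)(1+u(y)g)$. Hence
\begin{equation}\label{W}
 Z_n(y)=q^n\xi(y)^m\,W_n(u(y)),\qquad
 W_n(u):=q^{-n}\sum_\sigma\prod_a\bigl(1+ug_a(\sigma)\bigr).
\end{equation}
We fix $y_0\in[0,1)$ and write $u_0:=u(y_0)\in(0,1/(1-p)]$. The M\"obius map
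$y\mapsto u(y)$ takes $[y_0,1]$ onto $[0,u_0]$, so we study $W_n$ on the domains
\[
 D_\delta:=\{u\in\mathbb C:\operatorname{dist}(u,[0,u_0])<\delta\}.
\]

Two thresholds enter the results. Call the density $r$ \emph{annealed} if, with
$m=\lfloor rn\rfloor$,
\begin{equation}\label{ann}
 \P\bigl(W_n(u_0)\ge e^{-\eta n}\bigr)\ge e^{-\eta n}
 \qquad\text{for every $\eta>0$ and all large $n$}.
\end{equation}
Let $\rc$ be the supremum of the annealed densities. This is a deliberately weak
version of the requirement in \eqref{dc}.

Next, for a fixed $h$ and positions $i\ne j$, define the $q\times q$ matrix
\begin{equation}\label{T}
 T(\alpha,\beta):=q^{-1}\E\bigl(g(\omega)\mid\omega_i=\alpha,\ \omega_j=\beta\bigr),
\end{equation}
with $\omega$ uniform in $[q]^k$. Its rows and columns sum to $0$ by (S). We make
$T$ random by choosing $h$ at random and the ordered pair $(i,j)$ uniformly. Then
$\E T$ and $\E(T\otimes T)$ are symmetric. Using the operator norm, let
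\[
 \lambda:=\|\E(T\otimes T)\|,\qquad \kappa:=rk(k-1),\qquad
 \rks:=\frac1{k(k-1)\lambda u_0^2}\in(0,\infty].
\]
The last quantity is the \emph{Kesten--Stigum bound}. Our main hypothesis is
\begin{equation}\label{hyp}
 r<\min(\rc,\rks).
\end{equation}

To describe the limit, take independent random variables
$N_\ell\sim\operatorname{Po}(\kappa^\ell/(2\ell))$ and $t_{\ell j}$, for
$\ell,j\ge1$. Here $t_{\ell j}$ is distributed as the trace of a product of
$\ell$ independent copies of $T$. Let
$\mu_\ell:=\kappa^\ell\tr((\E T)^\ell)/(2\ell)$ and
\begin{equation}\label{lim}
 W(u):=\det(I-\kappa u\E T)^{-1/2}\prod_{\ell=1}^\infty
 \Bigl(e^{-\mu_\ell u^\ell}\prod_{j=1}^{N_\ell}(1+t_{\ell j}u^\ell)\Bigr).
\end{equation}
We write $\cH(D)$ for the space of analytic functions on $D$ with locally uniform
convergence. In the next three theorems, $\delta$, $C$ and the algorithm depend
only on the model, $r$ and $y_0$.

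\begin{theorem}\label{Tlim}
Assume \eqref{hyp}. For some $\delta>0$, the product \eqref{lim} converges
a.s.\ in $\cH(D_\delta)$, and $W_n\dto W$ in $\cH(D_\delta)$. The same holds
conditionally on $G$ being proper, with $N_1$ replaced by $0$.
\end{theorem}

\begin{theorem}\label{Tzero}
Assume \eqref{hyp}, and if $y_0=0$ assume also \textup{(E)}. Condition on $G$
being proper. For some $\delta>0$, w.h.p.\ $W_n$ has no zero in $D_\delta$, and
the branch of $\log W_n$ that vanishes at $0$ satisfies $|\log W_n|\le\log n$ on
$D_\delta$.
\end{theorem}

\begin{theorem}\label{Talg}
In the setting of Theorem~\ref{Tzero}, let $y_0$ be rational. There are a
constant $C$ and a deterministic algorithm which, w.h.p.\ and then for every
$\eps\in(0,1)$, computes $\log Z_n(y_0)$ with additive error at most $\eps$ in
time $n(\eps^{-1}\log n)^C$.
\end{theorem}

The following converse holds without \eqref{hyp}.

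\begin{theorem}\label{Tconv}
For all $r,\delta,\eta>0$,
\[
 \P\bigl(W_n\text{ has no zero in $D_\delta$, and }|\log W_n(u_0)|>\eta n\bigr)\to0.
\]
In particular, if $r>\rc$ and $m=\lfloor rn\rfloor$, then the probability that
$W_n$ has no zero in $D_\delta$ has lower limit $0$.
\end{theorem}

\begin{example}[Not-all-equal $k$-SAT]
Let $q=2$, $k\ge3$ and $y_0=0$. Give each position a uniformly random sign, and
let $h=1$ when all $k$ literals are equal. Then (S), (B) and (E) hold with
$p=2^{1-k}$. Moreover $\lambda=p^2$, so $\rks=(2^{k-1}-1)^2/(k(k-1))$.

Achlioptas and Moore \cite{AM} proved that $\E Z_n(0)^2=O\bigl((\E Z_n(0))^2\bigr)$
for $r\le2^{k-1}\log2-O(1)$. This implies \eqref{ann}, by the Paley--Zygmund
inequality. For large $k$, Theorem~\ref{Talg} therefore counts the solutions at
all densities up to $2^{k-1}\log2-O(1)$. For $r\ge2^{k-1}\log2$ there are
w.h.p.\ no solutions, by the first moment.
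\end{example}

\begin{remark}
The scheme of tightness followed by identification has also been used for
characteristic polynomials of random matrices \cite{BCG,CLZ}. The passage from a
zero-free region to an algorithm is Barvinok's method \cite{Bar}, and the
computation of the coefficients from connected subgraphs follows Patel and Regts
\cite{PR}. Second moments at complex parameters were combined with Barvinok's
method by Eldar and Mehraban \cite{EM} for permanents. The work closest to ours
is that of Bencs, Huang, Lee, Liu and Regts \cite{BHLLR}, who obtain zero-free
regions and quasi-polynomial algorithms in this way for mean-field spin glasses
in the second moment regime.

In general the second moment is exponentially too large near $\rc$. We therefore
discard assignments with a heavy cluster around them, as was done for a real
parameter in \cite{CZ}. The main new point is that this truncation can be made
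exponentially accurate under one and under two planted assignments, in the whole
range \eqref{hyp}. This accuracy is what allows the parameter to leave the real
axis. The test with extra constraints in Lemma~\ref{Ltest} is in the spirit of
the relations between recovery and testing in \cite{MSS}.
\end{remark}

\begin{problem}
Ordinary $k$-SAT does not satisfy (S). Its solutions can be counted at densities
up to $2^k/k^{O(1)}$ \cite{CLWYY}. Does Theorem~\ref{Tzero} have an analogue for
$k$-SAT up to condensation, with a normalization that depends on the instance?
\end{problem}

After the preliminaries in Section~\ref{Sprel}, we find the limits of the Taylor
coefficients of $W_n$ in Section~\ref{Scoef}. Sections~\ref{Sort} and
\ref{Splant} contain the estimates that give tightness in Section~\ref{Stight}.
Theorems~\ref{Tlim}, \ref{Tzero} and \ref{Tconv} are proved in
Section~\ref{Spf}, Theorem~\ref{Talg} in Section~\ref{Salg}, and
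Theorem~\ref{Tcol} in Section~\ref{Scol}.

\section{Preliminaries and notation}\label{Sprel}

\subsection{Notation}
Brackets $\langle\cdot\rangle$ denote the average over independent uniform
$\sigma,\tau\in[q]^n$, and $\langle\cdot\rangle_\tau$ the average over $\tau$
alone. The symbol $\E$ refers to the random constraints. Let
\[
 w_\sigma(u):=\prod_a\bigl(1+ug_a(\sigma)\bigr),
\]
so that $W_n(u)=\langle w_\sigma(u)\rangle$. Note that $g_a(\sigma)\in\{p,p-1\}$.
By (B), $\E g_a(\sigma)\le0$ for every $\sigma$. Consequently,
\begin{equation}\label{sub}
 w_\sigma(v)\ge0\quad\text{and}\quad\E w_\sigma(v)\le1
 \qquad\text{for }0\le v\le1/(1-p).
\end{equation}
By independence, $\E\bigl[w_\sigma(u)\overline{w_\tau(u)}\bigr]=f_u(\sigma,\tau)^m$,
where
\[
 f_u(\sigma,\tau):=\E\bigl[(1+ug_a(\sigma))(1+\bar ug_a(\tau))\bigr].
\]
Positive constants $c,C$ may change from line to line. They may depend on the
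model, $r$ and $y_0$. In Sections~\ref{Sort}--\ref{Stight} they do not depend
on $\delta$.

\subsection{Random analytic functions}
The next lemma is the principle of \cite[Section 2.2]{FJ}, with Taylor
coefficients in place of values on a set with a limit point.

\begin{lemma}\label{LFJ}
Let $D$ be a domain containing $0$, and let $F_n$ and $F$ be random elements of
$\cH(D)$.
\begin{enumerate}
\item[(i)] If $\limsup_n\sup_{u\in D}\E|F_n(u)|<\infty$, then $(F_n)$ is tight.
\item[(ii)] If $(F_n)$ is tight, and the Taylor coefficients of $F_n$ at $0$
converge jointly in distribution to those of $F$, then $F_n\dto F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cauchy's formula bounds $\E\sup_K|F_n|$ uniformly in large $n$, for each
compact $K\subset D$. Tightness follows from Markov's inequality and Montel's
theorem.

(ii) The map from $\cH(D)$ to $\mathbb C^{\mathbb N}$ that gives the Taylor
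coefficients is a continuous injection between Polish spaces. It therefore has a
Borel inverse on its range. Hence every subsequential limit of $F_n$ has the law
of $F$.
\end{proof}

\subsection{Monotonicity}
Let $A_n(m,v):=\E\min(W_n(v),1)$ for an instance with $m$ constraints. Then
\eqref{ann} is equivalent to $A_n(\lfloor rn\rfloor,u_0)=e^{-o(n)}$.

\begin{lemma}\label{Lmono}
$A_n(m,v)$ is non-increasing in $m$ and in $v\in[0,1/(1-p)]$.
\end{lemma}

\begin{proof}
When a random constraint is added, the conditional mean of the new $W_n(v)$ is at
most the old one, by (B). The function $\min(\cdot,1)$ is concave and
non-decreasing, so Jensen's inequality gives the first claim.

Let $0\le\theta\le1$, and retain each constraint independently with probability
$\theta$. Given $G$, the mean of $W_n(v)$ for the retained instance is
$W_n(\theta v)$. Thus
$A_n(m,\theta v)\ge\E A_n(\operatorname{Bi}(m,\theta),v)\ge A_n(m,v)$.
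\end{proof}

\section{The Taylor coefficients}\label{Scoef}

\begin{lemma}\label{Lcoef}
For every $r>0$, the coefficients of $W_n(u)$ converge jointly in distribution to
those of the formal power series
\begin{equation}\label{formal}
 \prod_{\ell=1}^\infty\prod_{j=1}^{N_\ell}(1+t_{\ell j}u^\ell).
\end{equation}
Conditionally on $G$ being proper, this holds with $N_1$ replaced by $0$.
\end{lemma}

\begin{proof}
Represent $G$ by the bipartite multigraph in which each position of each
constraint is an edge from that constraint to a variable. An \emph{$\ell$-cycle}
is a cycle through $\ell$ constraints and $\ell$ variables. Thus $G$ is proper if
and only if it has no $1$-cycle. A cycle enters and leaves each of its
constraints at two different positions, which define a matrix \eqref{T}. The
\emph{weight} of the cycle is the trace of the product of these matrices in
cyclic order.

Expanding \eqref{W} gives
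\[
 W_n(u)=\sum_Su^{|S|}t(S),\qquad t(S):=\Bigl\langle\prod_{a\in S}g_a(\sigma)\Bigr\rangle,
\]
where $S$ ranges over sets of constraints. The function $t$ is multiplicative
over connected components. By (S), $t(S)=0$ if some $a\in S$ has at most one
position whose variable also occupies another position in $S$.

Fix $K$. A connected set of $j$ constraints with at least two independent cycles
involves at most $j(k-1)-1$ variables. The expected number of such sets with
$j\le K$ is thus $O(1/n)$, and we may assume that there is none.

Let $S$ be connected, with $1\le|S|\le K$ and $t(S)\ne0$. After the variables of
degree $1$ are deleted, its graph has minimum degree at least $2$, and is
therefore a cycle. Conversely, the constraints of any cycle of length at most $K$
form a set of this shape. Averaging first over the deleted variables shows that
$t(S)$ is the weight of the cycle. Moreover, for distinct cycles of total length
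at most $K$, no variable belongs to constraints of two of them. It follows that,
modulo $u^{K+1}$, $W_n(u)$ is the product of $1+tu^\ell$ over all cycles, where
$\ell$ is the length and $t$ the weight.

An $\ell$-cycle can be rooted at a variable and oriented in $2\ell$ ways. Hence
the expected number of $\ell$-cycles of weight $t$ tends to
$\kappa^\ell\P(t_{\ell1}=t)/(2\ell)$. For each $\ell$ there are finitely many
possible weights. In the joint factorial moments of these counts, overlapping
cycles contribute $O(1/n)$ as above, and disjoint cycles contribute
asymptotically the product of the means. So the counts converge to independent
Poisson variables, and both claims follow.
\end{proof}

\section{Nearly orthogonal pairs}\label{Sort}

In Sections~\ref{Sort}--\ref{Stight} we assume \eqref{hyp}. For two assignments,
define $\Delta=\Delta(\sigma,\tau)\in\mathbb R^{q^2}$ by
\[
 \Delta_{\alpha\beta}:=n^{-1}\#\{x:\sigma_x=\alpha,\ \tau_x=\beta\}-q^{-2},
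\]
and let $|\Delta|$ be its Euclidean norm.

\begin{lemma}\label{Lort}
There exist $\chi,\delta_0>0$ and $s>1$ such that, for all large $n$ and all
$u\in D_{\delta_0}$,
\begin{equation}\label{ort}
 \av{\one\{|\Delta|\le\chi\}\max(1,|f_u(\sigma,\tau)|)^{sm}}\le C.
\end{equation}
\end{lemma}

\begin{proof}
For a random constraint, the pairs $(\sigma_{x_i},\tau_{x_i})$ are independent
with distribution $q^{-2}+\Delta$. We expand their joint law in powers of
$\Delta$. By (S), the constant and linear terms contribute nothing to
$\E g_a(\sigma)$, $\E g_a(\tau)$ or $\E[g_a(\sigma)g_a(\tau)]$. The first two are
therefore $O(|\Delta|^2)$, and \eqref{T} gives
\[
 \E[g_a(\sigma)g_a(\tau)]
 =\binom k2q^2\,\Delta^{\mathsf T}\E(T\otimes T)\Delta+O(|\Delta|^3).
\]
Recall that $\E g_a(\sigma)\le0$ and $\E g_a(\tau)\le0$. For
$u\in D_{\delta_0}$ we have $\Re u\ge-\delta_0$ and $|u|\le u_0+\delta_0$. Using
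$\log|f|\le\Re(f-1)+\frac12|f-1|^2$, we find, for $|\Delta|\le\chi$,
\[
 \log\max(1,|f_u|)\le\binom k2q^2\bigl(\lambda u_0^2+C(\delta_0+\chi)\bigr)|\Delta|^2.
\]
Since $r<\rks$, we may fix $\theta$ with $\kappa\lambda u_0^2<\theta<1$. If
$\delta_0$, $\chi$ and $s-1$ are small, then the quantity averaged in
\eqref{ort} is at most $\exp(\theta nq^2|\Delta|^2/2)$ for large $n$.

By Stirling's formula, each possible value of $\Delta$ with $|\Delta|\le\chi$ has
probability at most
\[
 Cn^{-(q^2-1)/2}\exp\bigl(-(1-C\chi)nq^2|\Delta|^2/2\bigr).
\]
These values lie in a translate of a lattice of dimension $q^2-1$ and mesh
$1/n$. For small $\chi$, the average is thus at most
$Cn^{-(q^2-1)/2}\sum_\Delta e^{-cn|\Delta|^2}\le C$.
\end{proof}

We fix $\chi$, $\delta_0$ and $s$, and write $\ort$ for the indicator of
$|\Delta|\le\chi$. By Hoeffding's inequality, there is $c_1>0$ such that, for
large $n$,
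\begin{equation}\label{far}
 \langle1-\ort\rangle\le e^{-2c_1n}.
\end{equation}

\section{Planted assignments}\label{Splant}

Let $0<\delta<\min(\delta_0,u_0,1/e)$. In this section $v\in[0,u_0-\delta]$ is
real, and $w_\sigma:=w_\sigma(v)$. All estimates hold for $n\ge n_0(\delta)$,
uniformly in $v$. Each factor $1+vg_a(\sigma)$ lies in
$[\delta(1-p),1/(1-p)]$. The ratio of the endpoints of this interval is $e^L$,
where
\begin{equation}\label{L}
 L:=\log\frac1{\delta(1-p)^2}\ge1.
\end{equation}

\subsection{Clusters}
We measure how well $\tau$ is aligned with $\sigma$ by
\[
 \psi(\sigma,\tau):=\E\bigl[(1+vg_a(\sigma))\,g_a(\tau)\bigr].
\]
By (B), $0<f_v(\sigma,\tau)\le1+v\psi(\sigma,\tau)$. Fix $\eta\in(0,1)$ so small
that $(1+u_0\eta)^m\le e^{c_1n}$ for large $n$. Define
\begin{align*}
 Y_\sigma(\theta)&:=\av{w_\tau\one\{\psi(\sigma,\tau)\ge\theta\}}_\tau,\\
 V_\sigma&:=\av{w_\tau(1-\ort)\one\{\psi(\sigma,\tau)<\eta\}}_\tau.
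\end{align*}
We think of $Y_\sigma(\theta)$ as the weight of the cluster around $\sigma$. By
\eqref{far} and the choice of $\eta$,
\begin{equation}\label{V}
 \av{\E[w_\sigma V_\sigma]}\le e^{-c_1n}.
\end{equation}

Since $r<\rc$, there is an annealed density $r'>r$. Put
$m':=\lfloor r'n\rfloor$ and
\[
 \pi_n:=A_n(m',u_0)=e^{-o(n)},\qquad b:=(r'-r)\eta^2/1024.
\]
We consider two sets of pairs $(\sigma,G)$:
\[
 \cE_1:=\{Y_\sigma(\eta/2)<e^{-2bn}\},\qquad
 \cE_2:=\{Y_\sigma(\eta)>e^{-bn}\}.
\]
For any set $\cE$ of such pairs, let
\[
 M_1(\cE):=\av{\E[w_\sigma\one_\cE]},\qquad
 M_2(\cE):=\av{\ort\E[w_\sigma w_\tau\one_\cE]}.
\]
The aim of this section is the following estimate.

\begin{lemma}\label{Lgap}
$M_1(\cE_2)+M_2(\cE_2)\le Ce^{-cn/L^2}$.
\end{lemma}

We shall show that $\cE_1$ is not exponentially small and that it is far from
$\cE_2$. Concentration of measure then forces $\cE_2$ to be exponentially small.

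\subsection{Concentration}
Introduce a \emph{blank} constraint, with $g_a\equiv0$. The definitions of
$w_\sigma$, $Y_\sigma$, $\cE_1$ and $\cE_2$ also make sense for instances
containing blanks.

We define two probability measures. Under $Q_1$, $\sigma$ is uniform; under
$Q_2$, $\sigma$ and $\tau$ are independent and uniform. Given the assignments,
the $m$ constraints are independent. Their densities with respect to the law of a
random constraint are, respectively,
\begin{equation}\label{dens}
 1+vg_a(\sigma)\qquad\text{and}\qquad
 \frac{(1+vg_a(\sigma))(1+vg_a(\tau))}{\max(1,f_v(\sigma,\tau))}.
\end{equation}
Both have total mass at most $1$, and the missing mass is given to the blank.
Then
\begin{equation}\label{MQ}
 M_1(\cE)\le Q_1(\cE),\qquad M_2(\cE)\le C\,Q_2(\cE)^{1-1/s}.
\end{equation}
The first inequality is immediate. For the second, use
$M_2(\cE)\le\av{\ort\max(1,f_v)^m\,Q_2(\cE\mid\sigma,\tau)}$, H\"older's
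inequality and Lemma~\ref{Lort}.

We use the Hamming distance in which each entry of an assignment and each
constraint counts as one coordinate.

\begin{lemma}\label{Lconc}
If two sets $\cE$ and $\cE'$ are at distance at least $\gamma n$, then
\[
 \min\bigl(Q_j(\cE),Q_j(\cE')\bigr)\le4e^{-c\gamma^2n},\qquad j=1,2.
\]
\end{lemma}

\begin{proof}
We may assume that both sets are non-empty. Let $F$ be the distance to $\cE$, and
let $\widetilde F$ be its conditional mean under $Q_j$ given the assignments.

Suppose that one entry of an assignment is changed. The factors $1+vg_a$ in
\eqref{dens} are bounded, and they change only if $a$ contains that variable,
which has probability at most $k/n$. The denominator is at least $1$ and changes
by $O(1/n)$. So the law of each constraint changes by $O(1/n)$ in total
variation. Coupling the constraints one by one shows that $\widetilde F$ changes
by at most $1+O(m/n)\le C$.

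Apply McDiarmid's inequality \cite{McD} to $F$ given the assignments, and then to
$\widetilde F$. This gives $Q_j(|F-\overline F|\ge z)\le4e^{-cz^2/n}$, where
$\overline F$ is the mean. One of the two sets is contained in
$\{|F-\overline F|\ge\gamma n/2\}$.
\end{proof}

\subsection{A test with extra constraints}
This is the step that uses $r<\rc$.

\begin{lemma}\label{Ltest}
$M_1(\cE_1)\ge\pi_n/2$ and $M_2(\cE_1)\ge\pi_n^2/64$.
\end{lemma}

\begin{proof}
Add to $G$ a family $G''$ of $m'':=m'-m\ge(r'-r)n/2$ further independent
constraints. Let $W'$ be $W_n(v)$ for the enlarged instance, and put
\[
 R:=\Bigl\langle w_\tau\prod_{a\in G''}\bigl(1+\tfrac\eta4g_a(\tau)\bigr)\Bigr\rangle_\tau ,
\]
where $w_\tau$ still refers to $G$. By \eqref{sub}, $R\ge0$ and $\E R\le1$.
Lemma~\ref{Lmono} and Markov's inequality give
\begin{equation}\label{test}
\begin{split}
 \pi_n\le\E\min(W',1)&\le e^{-bn}+\E\bigl[W'\one\{R<e^{bn}\}\bigr]\\
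 &\le e^{-bn}+\av{\E\bigl[w_\sigma P_\sigma(R<e^{bn})\bigr]}.
\end{split}
\end{equation}
Here $P_\sigma$ means that $G$ is fixed and the constraints of $G''$ are drawn
independently from the first law in \eqref{dens}, blanks included.

Suppose that $(\sigma,G)\notin\cE_1$. Let $\nu$ be the probability measure on
assignments proportional to $w_\tau\one\{\psi(\sigma,\tau)\ge\eta/2\}$. By
Jensen's inequality,
\[
 \log R\ge-2bn+\sum_{a\in G''}X_a,\qquad
 X_a:=\int\log\bigl(1+\tfrac\eta4g_a(\tau)\bigr)\,d\nu(\tau).
\]
Under $P_\sigma$ the $X_a$ are independent, $|X_a|\le\eta/2$, and $g_a(\tau)$ has
mean $\psi(\sigma,\tau)$. Since $\log(1+z)\ge z-z^2$ for $|z|\le\frac12$, the
mean of $X_a$ is at least $\eta^2/8-\eta^2/16=\eta^2/16$. Hoeffding's inequality
yields
\[
 P_\sigma\Bigl(\sum_{a\in G''}X_a<m''\eta^2/32\Bigr)\le e^{-m''\eta^2/512}\le e^{-bn}.
\]
As $m''\eta^2/32\ge3bn$, we get $P_\sigma(R<e^{bn})\le e^{-bn}$. Now \eqref{test}
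and \eqref{sub} give $\pi_n\le2e^{-bn}+M_1(\cE_1)$. This proves the first claim,
since $\pi_n=e^{-o(n)}$.

For the second claim, note that
\[
 M_1\bigl(W_n(v)<\pi_n/8\bigr)=\E\bigl[W_n(v)\one\{W_n(v)<\pi_n/8\}\bigr]\le\pi_n/8.
\]
Also, \eqref{V} gives $M_1(V_\sigma>\pi_n/32)\le32e^{-c_1n}/\pi_n\le\pi_n/8$.
Removing these two sets from $\cE_1$ leaves a set of $M_1$-measure at least
$\pi_n/4$. On that set,
\[
 \av{\ort w_\tau}_\tau\ge W_n(v)-Y_\sigma(\eta/2)-V_\sigma\ge\pi_n/16.
\]
Finally, $M_2(\cE_1)$ is the integral of $\av{\ort w_\tau}_\tau$ over $\cE_1$
with respect to $M_1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lgap}]
Changing one entry of $\sigma$ changes each $\psi(\sigma,\tau)$ by at most
$u_0k/n$. Changing one constraint multiplies each $w_\tau$ by at least $e^{-L}$.
Let
\[
 \gamma:=L^{-1}\min\bigl(b,\ \eta/(2u_0k)\bigr).
\]
If we start in $\cE_2$ and change at most $\gamma n$ coordinates, then the new
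value of $Y_\sigma(\eta/2)$ is at least $e^{-bn}$ times the old value of
$Y_\sigma(\eta)$. It thus exceeds $e^{-2bn}$. Hence $\cE_1$ and $\cE_2$ are at
distance at least $\gamma n$.

By Lemma~\ref{Ltest} and \eqref{MQ}, $Q_j(\cE_1)\ge e^{-o(n)}$ for $j=1,2$,
uniformly in $v$. For large $n$, Lemma~\ref{Lconc} therefore gives
$Q_j(\cE_2)\le4e^{-c\gamma^2n}$. A second use of \eqref{MQ} completes the proof.
\end{proof}

\section{Tightness}\label{Stight}

\begin{lemma}\label{Ltight}
For every sufficiently small $\delta>0$, we have $\E|W_n(u)|\le C$ for all
$u\in D_\delta$ and all large $n$. Hence $(W_n)$ is tight in $\cH(D_\delta)$.
\end{lemma}

\begin{proof}
Let $u\in D_\delta$. Choose $v'\in[0,u_0]$ with $|u-v'|<\delta$, and put
$v:=\max(v'-\delta,0)\in[0,u_0-\delta]$. Then
\begin{align*}
 |1+up|&\le1+vp+2\delta\le(1+2\delta)(1+vp),\\
 |1-u(1-p)|&\le1-(v'-\delta)(1-p)\le(1+\delta)\bigl(1-v(1-p)\bigr).
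\end{align*}
Consequently,
\begin{equation}\label{dom}
 |w_\sigma(u)|\le e^{2\delta m}w_\sigma(v).
\end{equation}
Apply Section~\ref{Splant} with this $v$. Let $I_\sigma$ be the indicator of
$(\sigma,G)\notin\cE_2$, and let $W^*:=\langle I_\sigma w_\sigma(u)\rangle$. By
\eqref{dom},
\begin{equation}\label{bad}
 \E|W_n(u)-W^*|\le e^{2\delta m}M_1(\cE_2).
\end{equation}

In
$\E|W^*|^2=\av{\E[I_\sigma I_\tau w_\sigma(u)\overline{w_\tau(u)}]}$ we insert
\[
 I_\sigma I_\tau=\ort-\ort(1-I_\sigma I_\tau)+(1-\ort)I_\sigma I_\tau .
\]
The first term contributes $\langle\ort f_u^m\rangle$, which is bounded by
Lemma~\ref{Lort}. By \eqref{dom} and the symmetry between $\sigma$ and $\tau$,
the second contributes at most $2e^{4\delta m}M_2(\cE_2)$ in absolute value. The
third contributes at most
\[
 e^{4\delta m}\av{\E\bigl[I_\sigma w_\sigma(v)(Y_\sigma(\eta)+V_\sigma)\bigr]}
 \le e^{4\delta m}\bigl(e^{-bn}+e^{-c_1n}\bigr),
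\]
by \eqref{sub} and \eqref{V}. Lemma~\ref{Lgap} and \eqref{bad} now give
\[
 \E|W^*|^2+\E|W_n(u)-W^*|\le C+C\exp\bigl(4\delta m-cn/L^2\bigr).
\]
By \eqref{L}, $\delta L^2\to0$ as $\delta\to0$, so the exponent is negative when
$\delta$ is small. This proves the bound, and Lemma~\ref{LFJ}(i) gives tightness.
\end{proof}

\section{Proofs of the theorems on convergence and zeros}\label{Spf}

\begin{proof}[Proof of Theorem~\ref{Tlim}]
Let $X_\ell:=\sum_{j\le N_\ell}t_{\ell j}-\mu_\ell$. Then $\E X_\ell=0$, and
\[
 \E X_\ell^2=\E\sum_{j\le N_\ell}t_{\ell j}^2
 =\frac{\kappa^\ell}{2\ell}\tr\bigl((\E(T\otimes T))^\ell\bigr)
 \le q^2(\kappa\lambda)^\ell .
\]
Hence, a.s., both $\sum_\ell|X_\ell u^\ell|$ and
$\sum_\ell\sum_{j\le N_\ell}|t_{\ell j}u^\ell|^2$ converge locally uniformly in
the disc $\kappa\lambda|u|^2<1$. This disc contains $D_\delta$ for small
$\delta$. The infinite product in \eqref{lim} therefore converges there, and
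equals
\begin{equation}\label{weier}
 \exp\Bigl(\sum_\ell X_\ell u^\ell\Bigr)
 \prod_\ell\prod_{j\le N_\ell}(1+t_{\ell j}u^\ell)e^{-t_{\ell j}u^\ell}.
\end{equation}

Next, let the $\omega_i$ be i.i.d.\ with distribution $q^{-1}+z$, where
$z\in\mathbb R^q$ has sum $0$. Expanding as in Lemma~\ref{Lort} gives
$\E g(\omega)=\binom k2q\,z^{\mathsf T}(\E T)z+O(|z|^3)$. By (B), $\E T$ is
negative semidefinite. So $\det(I-\kappa u\E T)^{-1/2}$ has an analytic branch on
$D_\delta$ with value $1$ at $0$, if $\delta$ is small. Thus
$W\in\cH(D_\delta)$ a.s.

Near $0$, this branch equals $\exp(\sum_\ell\mu_\ell u^\ell)$. The Taylor series
of $W$ is therefore \eqref{formal}, and Lemmas~\ref{Lcoef}, \ref{Ltight} and
\ref{LFJ}(ii) give $W_n\dto W$. Tightness survives conditioning on an event whose
probability is bounded below, so the same argument applies to proper instances.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tzero}]
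By \eqref{weier}, when $N_1=0$ every zero of $W$ is a zero of a polynomial
\begin{equation}\label{fac}
 1+u^\ell\tr(T_1\cdots T_\ell),\qquad\ell\ge2,
\end{equation}
where $T_1,\dots,T_\ell$ are among the finitely many matrices \eqref{T}. We show
that none of these polynomials vanishes in $D_\delta$ if $\delta$ is small.

Let $J$ be the $q\times q$ matrix of ones. For $v\in[0,u_0]$, the matrix
$P:=J/q+vT$ is doubly stochastic, with entries
$q^{-1}\E(1+vg(\omega)\mid\omega_i=\alpha,\omega_j=\beta)$. Each of its rows and
columns has more than $q/2$ positive entries. Indeed, all entries are positive if
$v<1/(1-p)$, and otherwise $y_0=0$ and (E) applies. Consequently a product of two
or more such matrices has only positive entries. This has two consequences.

First, the value of \eqref{fac} at $v$ is $\tr(P_1\cdots P_\ell)>0$.

Second, for $v=u_0$ the matrix $P^{\mathsf T}P=J/q+u_0^2T^{\mathsf T}T$ has
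positive entries. The Perron--Frobenius theorem then gives $u_0\|T\|<1$.

For small $\delta$ we thus have $\|uT\|\le\theta<1$ for all $u\in D_\delta$ and
all $T$. Then \eqref{fac} has no zero in $D_\delta$ once $q\theta^\ell<1$. The
remaining polynomials are finite in number and positive on $[0,u_0]$, so it
suffices to decrease $\delta$.

Hence the conditional limit $W$ a.s.\ has no zero in $D_\delta$. Consider the
functions $F\in\cH(D_\delta)$ with $F(0)=1$. Those without zeros in
$\overline{D_{\delta/2}}$ form a relatively open set, on which
$\sup_{D_{\delta/2}}|\log F|$ is finite and continuous. By Theorem~\ref{Tlim},
$W_n$ lies in this set w.h.p., and the supremum is bounded in probability. This
proves the theorem with $\delta/2$ in place of $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tconv}]
If $W_n$ has no zero in the convex set $D_\delta$, let $F_n:=n^{-1}\log W_n$,
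with $F_n(0)=0$. Otherwise let $F_n:=0$. Since $|W_n(u)|\le(1+|u|)^m$, the real
part of $F_n$ is bounded above by a constant. Together with $F_n(0)=0$, this
places all $F_n$ in a fixed compact subset of $\cH(D_\delta)$.

By Lemma~\ref{Lcoef}, each Taylor coefficient of $\log W_n$ at $0$ is bounded in
probability. Those of $F_n$ thus tend to $0$. Lemma~\ref{LFJ}(ii) shows that
$F_n\dto0$, and evaluating at $u_0$ gives the first claim.

If $r>\rc$, then \eqref{ann} fails. So $\P(W_n(u_0)\ge e^{-\eta n})\to0$ along a
subsequence, for some $\eta>0$, and the second claim follows from the first.
\end{proof}

\section{The algorithm}\label{Salg}

\begin{lemma}\label{Lcomp}
There is a deterministic algorithm which, w.h.p.\ and then for every $K\ge1$,
computes the Taylor coefficients of $\log W_n$ at $0$ up to order $K$ exactly, in
time $n(\log n)^CC^K$.
\end{lemma}

\begin{proof}
For a set $S$ of constraints, let $W_S$ be the polynomial in \eqref{W} for the
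instance consisting of $S$. Define the formal power series
\[
 \Lambda_S:=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\log W_{S'} .
\]
Suppose for a moment that each constraint $a$ has its own indeterminate $u_a$.
Then $\Lambda_S$ is the sum of the monomials of $\log W_n$ that involve exactly
the $u_a$ with $a\in S$. Hence $\Lambda_S$ is divisible by $u^{|S|}$. It vanishes
if $S$ is disconnected, because $\log W_S$ is a sum over the components of $S$.
Therefore
\begin{equation}\label{clus}
 \log W_n\equiv\sum_{\substack{S\text{ connected}\\1\le|S|\le K}}\Lambda_S
 \pmod{u^{K+1}}.
\end{equation}
Each $W_{S'}$ can be found by summing over at most $q^{kK}$ assignments. So each
term of \eqref{clus} is computed to order $K$ in time $C^K$. Since $q^kp$ is an
integer, all the coefficients are rational with common denominator $K!\,q^{2kK}$.

It remains to list the connected sets. Given a tree on $j$ specified constraints,
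the probability that every two adjacent ones share a variable is at most
$(k^2/n)^{j-1}$. By Cayley's formula, the expected number of connected sets of
size $j$ is at most
\[
 \binom mjj^{j-2}(k^2/n)^{j-1}\le nC^j/j^2 .
\]
Markov's inequality and a union bound show that w.h.p., for all $j$
simultaneously, their number is at most $C^jn\log n$. This remains true after
conditioning on $G$ being proper.

We generate the connected sets of size $j+1$ from those of size $j$ by adding a
constraint that shares a variable, and remove repetitions by sorting. Each set is
generated at most $(j+1)^C$ times. The time bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Talg}]
Let $\delta$ be as in Theorem~\ref{Tzero}, and note that $u_0$ is rational. As in
\cite{Bar}, we use a number $\rho>1$ and a polynomial $\varphi$ with rational
coefficients such that
\[
 \varphi(0)=0,\qquad\varphi(1)=u_0,\qquad
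 \varphi(\{|z|\le\rho\})\subset D_\delta .
\]
To obtain them, take $\theta>0$ small and consider
$-\theta\log\bigl(1-(1-e^{-u_0/\theta})z\bigr)$. This function has the required
values at $0$ and $1$. On the closed unit disc, its real part lies in
$[-\theta\log2,u_0]$ and its imaginary part in $[-\pi\theta/2,\pi\theta/2]$. It
therefore maps a slightly larger closed disc into $D_\delta$. Now approximate it
uniformly on that disc by a rational polynomial with the same values at $0$
and $1$.

Suppose that $G$ satisfies the conclusions of Theorem~\ref{Tzero} and
Lemma~\ref{Lcomp}; neither involves $\eps$. Write
$\log W_n(\varphi(z))=\sum_{j\ge1}B_jz^j$. Cauchy's estimates give
$|B_j|\le\rho^{-j}\log n$, and so
\[
 \Bigl|\log W_n(u_0)-\sum_{j=1}^KB_j\Bigr|\le\frac{\rho^{-K}\log n}{\rho-1}.
\]
This is at most $\eps/2$ for some $K=O(\log(\eps^{-1}\log n))$. Since
$\varphi(0)=0$, the numbers $B_1,\dots,B_K$ are obtained from the first $K$
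coefficients of $\log W_n$ by composing truncated series. The algorithm outputs
\[
 n\log q+m\log\xi(y_0)+\sum_{j=1}^KB_j ,
\]
evaluated to accuracy $\eps/2$. By \eqref{W} the total error is at most $\eps$,
and Lemma~\ref{Lcomp} gives the running time.
\end{proof}

\section{The case of graph colourings}\label{Scol}

We use one published result on the threshold \eqref{dc}. For every $q\ge3$,
\begin{equation}\label{ks}
 \dc(q)\le(q-1)^2 .
\end{equation}
This is the Kesten--Stigum bound on condensation, proved in \cite{CKM}. The
reference is needed only for $q=3,4$. Indeed, $Z_n(0)^{1/n}$ never lies in
$(0,1)$, so $\dc(q)\le2\log q/|\log(1-1/q)|$, and this is less than $(q-1)^2$
when $q\ge5$.

\begin{proof}[Proof of Theorem~\ref{Tcol}]
Take $k=2$, $h(\alpha,\beta)=\one\{\alpha=\beta\}$, $y_0=0$ and $r=d/2$. Then (S)
holds with $p=1/q$, (B) follows from the Cauchy--Schwarz inequality, and (E)
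holds because $q-1>q/2$. Furthermore,
\[
 T=-q^{-1}(I-J/q),\qquad\lambda=q^{-2},\qquad u_0=\frac q{q-1},\qquad
 2\rks=(q-1)^2 .
\]

Given that it has $m$ edges, $G(n,d/n)$ is our random instance conditioned on
having no loops or multiple edges. That event has probability bounded below,
uniformly for $m\le Cn$. Also, w.h.p.\ the number of edges is within $n^{2/3}$ of
$dn/2$. Theorems~\ref{Tzero}--\ref{Tconv} hold for every sequence $m$ with
$m/n\to r$, with the same constants. Their conclusions therefore hold uniformly
in this range of $m$, and so they transfer to $G(n,d/n)$.

Let $d<\dc(q)$. Then $r<\rks$ by \eqref{ks}. Choose $d'>d$ for which the
convergence in \eqref{dc} holds, and choose $r'\in(d/2,d'/2)$. Fix $\eta>0$.
W.h.p., $G(n,d'/n)$ has $d'n/2+o(n)$ edges and satisfies
$W_n(u_0)\ge e^{-\eta n}$. Hence, for large $n$, there is $m\in[r'n,d'n]$ with
$A_n(m,u_0)\ge ce^{-\eta n}$. By Lemma~\ref{Lmono}, $r'$ is annealed, and thus
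$r<\rc$. So \eqref{hyp} holds, and (i) and (ii) follow from \eqref{W} and
Theorems~\ref{Tzero} and \ref{Talg}.

Conversely, suppose that a set $U$ as in (i) exists. Then, for some $\delta>0$,
w.h.p.\ $W_n$ has no zero in $D_\delta$. Theorem~\ref{Tconv} gives
$n^{-1}\log W_n(u_0)\to0$ in probability. By \eqref{W}, this is the convergence
in \eqref{dc}. Hence $d\le\dc(q)$, which proves (iii).
\end{proof}

\end{document}
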